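\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\title{The Jensen--Varadhan functional and the quasi-potential of concave conservation laws with boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute the quasi-potential of a scalar conservation law on an interval with reservoirs, for every strictly concave exclusion-like flux and every strictly convex entropy. This removes the symmetry hypothesis from a theorem of Bahadoran and extends it to the Jensen--Varadhan action. The main step proves his conjecture that one entropy controls all the others: the Jensen--Varadhan functional equals the kinetic functional of Bellettini et al.\ on all weak solutions. Together with a theorem of Quastel and Tsai, the proof also identifies the hydrodynamic rate function of TASEP with the Jensen--Varadhan functional.
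\end{abstract}

\section{Introduction}
Fix $K>0$ and a flux $f$ such that
\begin{equation}\label{flux}
f\in C^1([0,K]),\qquad f\text{ is strictly concave},\qquad f(0)=f(K)=0 .
\end{equation}
We study the equation
\begin{equation}\label{cl}
\partial_t\rho+\partial_xf(\rho)=0
\end{equation}
for $0<x<1$. Reservoirs of densities $\rho_l,\rho_r\in[0,K]$ act at the two ends in the sense of Bardos, le Roux and N\'ed\'elec (BLN, \cite{bln}). This is the hydrodynamic equation of open asymmetric particle systems (\cite{ba}). Their large deviations are expected to be carried by weak solutions that violate the entropy condition or the BLN condition, at a cost set by the equilibrium entropy $h$. The quasi-potential $V[\rho]$ is the least cost of creating a profile $\rho$ from a stationary state. It is the candidate rate function for the steady state.

Two bulk costs are in use. Jensen and Varadhan (\cite{jen,var}) introduced the positive part $J^0$ of the production of the single entropy $h$, for the totally asymmetric exclusion process (TASEP). The kinetic cost $I^0\ge J^0$ of \cite{bbmn,mar} involves all Kru\v zkov entropies. The quasi-potential on the torus was found in \cite{bcm}. With reservoirs, Bahadoran (\cite{bah}) identified $V$ with an extension of the functional of Derrida, Lebowitz and Speer (\cite{dls}; see \cite{bz,hy} for rigorous results on exclusion processes). His theorem has three restrictions. The flux must be an even function of the chemical potential $h'(\rho)$. The bulk cost must be $I^0$. Finally, $f$ and $h$ must be $C^2$ on $[0,K]$ and uniformly concave and convex, which leaves out the Bernoulli entropy. He conjectured that if the production of $h$ is a measure, then so are all entropy productions, and noted that this would lift the second restriction.

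We remove all three restrictions. Theorem \ref{th1} states that $I^0=J^0$, which proves the conjecture. It was known that the two functionals have the same zeros (\cite{pan1,dow}), and Lamy and Otto (\cite{lo}) made this quantitative for Burgers' equation. Marconi (\cite{marc}, see also \cite{amt}) proved that entropy production is concentrated on curves. This gives $I^0=J^0$ for Burgers' equation, but it assumes that \emph{all} entropy productions are measures. Theorem \ref{th2} computes $V$ with no symmetry assumption. Corollary \ref{cor} concerns TASEP on $\mathbb Z$. Quastel and Tsai (\cite{qt}) proved a full large deviation principle whose rate function is the relaxation of $J^0$ from a class of elementary solutions. We show that this relaxation is $J^0$ itself, as proposed in \cite{jen,var}.

Theorem \ref{th1} rests on a sharp inequality for the height function: a maximum can only be raised by producing a definite amount of entropy. We test the entropy production against a function of the height, an idea from \cite{dow,lo} that goes back to Tartar's inequality \cite{tar}. The inequality yields a backward curve from every point, by the extremal aiming argument of \cite{ks}. Placing non-entropic shocks (antishocks) along finitely many such curves, we approximate the solution at kinetic cost at most $J^0$. These approximations resemble the elementary solutions of \cite{qt} and the planted networks of \cite{ddv}.

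Our minimizing paths follow the pattern of \cite{bah}, and for $\rho_l\ge\rho_r$ they are the ones found there. For $\rho_l<\rho_r$ the reversed path has one antishock, whose values are now given by an equal-area rule in the chemical potential. We do not classify all minimizers, and we do not treat non-concave fluxes.

Section \ref{s2} contains the definitions and results. Section \ref{s3} proves Theorem \ref{th1} and prepares the proof of Theorem \ref{th2}, which is completed in Section \ref{s4} for $\rho_l<\rho_r$ and in Section \ref{s5} for $\rho_l\ge\rho_r$. Corollary \ref{cor} is proved in the appendix.

\section{The setting and results}\label{s2}
Let $\rho^*$ be the maximizer of $f$, let $\varphi$ be the decreasing involution of $[0,K]$ with $f\circ\varphi=f$, and set $\lambda=\max|f'|$. We assume that $h$ is continuous and strictly convex on $[0,K]$, and $C^1$ on $(0,K)$. The derivatives $h'(0)$ and $h'(K)$ may be infinite, but $\theta_l=h'(\rho_l)$ and $\theta_r=h'(\rho_r)$ are assumed finite. We write $dh'$ for the Stieltjes measure of $h'$ on $(0,K)$. Let $r:\R\to[0,K]$ be the inverse of $h'$, extended by $0$ and $K$ outside the range of $h'$, and let $j=f\circ r$. For $\theta\in\R$ put
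\begin{equation}\label{rel}
h_\theta(\rho)=\int_\theta^{h'(\rho)}[\rho-r(\sigma)]\,d\sigma,\qquad
g_\theta(\rho)=\int_\theta^{h'(\rho)}[f(\rho)-j(\sigma)]\,d\sigma .
\end{equation}
Then $h_\theta'=h'-\theta$, $g_\theta'=h_\theta'f'$ and $|g_\theta|\le\lambda h_\theta$. The function $h_{h'(c)}$ is the entropy relative to the density $c$.

\medskip\noindent\textbf{Bulk action.}
Let $\rho$ be a $[0,K]$-valued weak solution of \eqref{cl} in an open set $\Omega\subset\R^2$. For a convex $\eta$ and $q'=\eta'f'$, let $\mu_\eta=\partial_t\eta(\rho)+\partial_xq(\rho)$. We write $\mu$ for $\mu_h$, and $m_v$ for the production of $\eta(\rho)=(\rho-v)^+$, so that $\mu=\int m_v\,dh'(v)$. Set
\[
\mu_\eta^+(\Omega)=\sup\{\langle\mu_\eta,\phi\rangle:\ \phi\in C_c^\infty(\Omega),\ 0\le\phi\le1\}.
\]
Lipschitz test functions give the same supremum. If it is finite, $\mu_\eta$ is a Radon measure and this is the mass of its positive part. If moreover $\Omega$ is a bounded rectangle, the negative part is finite too, because $\langle\mu_\eta,\phi\rangle$ stays bounded along standard cutoffs. Define
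\[
J^0_\Omega[\rho]=\mu^+(\Omega),\qquad I^0_\Omega[\rho]=\int_0^Km_v^+(\Omega)\,dh'(v).
\]
Both are $+\infty$ if $\rho$ is not a weak solution. Clearly $J^0\le I^0$.

\begin{theorem}\label{th1}
For every open set $\Omega$, $I^0_\Omega=J^0_\Omega$. When these are finite, the measure $\mu^+$ equals $\int m_v^+\,dh'(v)$ and is concentrated on countably many Lipschitz curves. In particular, if $h''\ge c>0$, then $\mu_\eta^+\le c^{-1}\|\eta''\|_\infty\,\mu^+$ for every convex $\eta\in C^2$.
\end{theorem}

The last assertion gives the conjecture of \cite{bah}, where $h''\ge c>0$ is a standing assumption. The proof does not use $f(0)=f(K)=0$, and by reflection it applies to strictly convex fluxes. Among nowhere affine fluxes this range is optimal. Indeed, any other such flux has a chord that crosses its graph, and the corresponding jump has $J^0<I^0$.

\medskip\noindent\textbf{Boundary action.}
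We use Panov's trace theorem (\cite{pan2}): if $f$ is nowhere affine and $m_v$ is a finite measure in a rectangle for a dense set of $v$, then $\rho$ has strong $L^1$ traces on the sides. By Theorem \ref{th1} this applies as soon as $J^0$ is finite. In that case $t\mapsto\rho(t,\cdot)$ is continuous in $L^1$, no entropy is produced on lines $t=\text{const}$, and Green's formula holds in rectangles. Following \cite{bd,bah}, set
\[
i^l(u,c)=\int\big[\mathrm{sgn}(u-c)(f(u)-f(v))\big]^+dh'(v),
\]
where $v$ runs between $u$ and $c$, and define $i^r$ in the same way with the negative part. Then
\begin{equation}\label{diff}
i^l(u,c)-i^r(u,c)=g_{h'(c)}(u),
\end{equation}
and the BLN conditions read
\begin{equation}\label{adm}
\begin{aligned}
i^l(u,c)=0&\iff u=c\ \text{ or }\ u\ge\max(\rho^*,\varphi(c)),\\
i^r(u,c)=0&\iff u=c\ \text{ or }\ u\le\min(\rho^*,\varphi(c)).
\end{aligned}
\end{equation}
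The action on a time interval $(a,b)$ is
\[
J_{(a,b)}[\rho]=J^0_{(a,b)\times(0,1)}[\rho]+\int_a^b\big[i^l(\rho(t,0^+),\rho_l)+i^r(\rho(t,1^-),\rho_r)\big]dt .
\]
By Theorem \ref{th1} it coincides with the action $I_{(a,b)}$ of \cite{bah}. For measurable initial and boundary data with values in $[0,K]$, there is a solution with $J^0=0$ that satisfies the BLN conditions (\cite{bln,ott,acw}). We call it the entropy solution.

\medskip\noindent\textbf{Stationary set.}
The set $\mathcal S$ of stationary profiles is as follows (\cite{ba}). If $\rho_l\ge\rho_r$, it consists of the constant that maximizes $f$ on $[\rho_r,\rho_l]$. The case $\rho_l\ge\rho^*\ge\rho_r$ is the maximal current (MC) phase. If $\rho_l<\rho_r$ and $f(\rho_l)\ne f(\rho_r)$, it consists of whichever of $\rho_l,\rho_r$ has the smaller flux. On the coexistence line, where $\rho_l<\rho_r$ and $f(\rho_l)=f(\rho_r)$, it consists of the profiles $\rho_l1_{(0,y)}+\rho_r1_{(y,1)}$ with $0\le y\le1$.

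\medskip\noindent\textbf{Static functional.}
\emph{First case: $\rho_l<\rho_r$.} Let $\Theta=\theta_r-\theta_l$ and $\Psi(c)=\int_c^{c+\Theta}j$. The function $\Psi$ tends to $0$ at $\pm\infty$. Where it is positive, $\Psi'(c)=j(c+\Theta)-j(c)$ is first positive and then negative, with a single zero. Also $\Psi'(\theta_l)=f(\rho_r)-f(\rho_l)$. Off the coexistence line there is therefore a unique $\alpha\ne\theta_l$ such that, with $\beta=\alpha+\Theta$,
\begin{equation}\label{area}
\int_\alpha^\beta j(\theta)\,d\theta=\int_{\theta_l}^{\theta_r}j(\theta)\,d\theta .
\end{equation}
On the coexistence line take $\alpha=\theta_l$ and $\beta=\theta_r$. Let $\rho_c$ be the mean of $r$ on $[\alpha,\beta]$, and set
\begin{equation}\label{S1}
S_0[\rho]=\int_0^1h_{\theta_l}(\rho(x))\,dx+\Theta\min_{0\le y\le1}\int_y^1[\rho_c-\rho(x)]\,dx .
\end{equation}
\emph{Second case: $\rho_l\ge\rho_r$.} Set
\begin{equation}\label{S2}
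S_0[\rho]=\int_0^1h_{\theta_l}(\rho(x))\,dx+\int_{\rho_r}^{\rho_l}\Big(\max_{0\le y\le1}\int_y^1[\rho(x)-\varphi(v)]\,dx\Big)dh'(v).
\end{equation}
In both cases let $S=S_0-S_0[\rho_s]$, where $\rho_s\in\mathcal S$. The choice of $\rho_s$ does not matter: on the coexistence line $h_{\theta_l}(\rho_r)=\Theta(\rho_r-\rho_c)$, so $S_0$ vanishes on $\mathcal S$. The functional $S$ is continuous for the $L^1$ norm.

\medskip\noindent\textbf{Quasi-potential.}
For a measurable $\rho:(0,1)\to[0,K]$, let $V[\rho]$ be the infimum of $J_{(-\infty,0)}$ over paths that converge in $L^1$ to $\rho$ as $t\to0$, and to an element of $\mathcal S$ as $t\to-\infty$.

\begin{theorem}\label{th2}
For every $\rho$, $V[\rho]=S[\rho]$ and the infimum is attained. Outside the MC phase, it is attained by a path that is stationary before some finite time.
\end{theorem}

Formula \eqref{S2} is the functional of \cite{bah} written level by level, so in this regime symmetry turns out to be irrelevant. Formula \eqref{S1} can be written as
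\[
S_0[\rho]=\min_y\Big\{\int_0^yh_{\theta_l}(\rho)\,dx+\int_y^1[h_{\theta_r}(\rho)+\kappa]\,dx\Big\},\qquad
\kappa=\int_\alpha^\beta r-\int_{\theta_l}^{\theta_r}r .
\]
If $j$ is even, then $\kappa=\int_{\rho_l}^{\rho_r}(\varphi(v)-v)\,dh'(v)$, and we recover \cite{bah}. That expression is wrong in general. On the coexistence line $\kappa=0$, whereas, for smooth $f$ and $h$, differentiation in $\rho_l$ shows that the integral vanishes along this line only in the symmetric case.

\begin{corollary}\label{cor}
Consider TASEP on $\mathbb Z$, with deterministic initial conditions whose rescaled heights converge to $U_{\rm ic}$. The rescaled height function on $[0,T]\times\R$ satisfies a large deviation principle at speed $N$ for the locally uniform topology. Its rate function is $J^0_{(0,T)\times\R}[\partial_xU]$, with the TASEP flux and the Bernoulli entropy, if $U$ is Lipschitz, $\partial_tU+f(\partial_xU)=0$ a.e.\ and $U(0,\cdot)=U_{\rm ic}$. It is $+\infty$ otherwise.
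\end{corollary}

\section{Analysis of entropy production}\label{s3}
\subsection{Height functions and antishocks}
A \emph{height function} is a Lipschitz function $U$ such that $\partial_xU=\rho\in[0,K]$ and $\partial_tU=-f(\rho)$ a.e. On a convex open set every weak solution has one. Put
\[
E(t,x)=\min_{0\le v\le K}[vx-tf(v)] .
\]
By mollification, a height function on a convex set satisfies
\begin{equation}\label{hl}
U(z')-U(z)\ge E(z'-z).
\end{equation}
For $z=(t,x)$, let $\Delta(z,\tau)$ be the triangle $\{(t',x'):t-\tau<t'<t,\ |x'-x|<\lambda(t-t')\}$. Its base is the side $t'=t-\tau$.

For $(\xi,a)\in\R^2$ define
\[
d(v)=[f(v)-\xi v+a]^+,\qquad \Lambda(\xi,a)=\int_\R d(r(\theta))\,d\theta .
\]
The function $\Lambda$ is convex and lower semicontinuous. If it is finite, then $d(0)=d(K)=0$ and $\Lambda=\int d\,dh'$. It is the cost per unit time of an antishock of speed $\xi$ along which $U$ grows at rate $a$. For $z=(t,x)$ and $z'=(t',x')$ with $t<t'$, set
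\[
c(z,z')=(t'-t)\,\Lambda\Big(\frac{x'-x}{t'-t},\frac{U(z')-U(z)}{t'-t}\Big).
\]
This vanishes exactly when \eqref{hl} is an equality.

The first two lemmas bound $\mu^+$ from below.

\begin{lemma}\label{key}
Let $U$ be a height function in $\Delta=\Delta(z,\tau)$. Let $\alpha<\beta$ be arbitrary, let $p$ and $\bar f$ be the means of $r$ and $j$ on $[\alpha,\beta]$, and let $W=U-px+\bar ft$. Then
\[
(\beta-\alpha)\Big[W(z)-\max_{\rm base}W\Big]\le\mu^+(\Delta).
\]
\end{lemma}

\begin{lemma}\label{curve}
If $\mu^+(\Delta)<\infty$, there is a $\lambda$-Lipschitz curve $x=\gamma(t)$ from the base of $\Delta$ to $z$ with the following property. For every open subarc $A$, with lower end $z'$ and upper end $z''$, we have $c(z',z'')\le\mu^+(A\cap\Delta)$.
\end{lemma}

The next two lemmas serve to construct solutions.

\begin{lemma}\label{max}
Let $U_1$ be a height function in $\Omega$, and $U_2$ one in $\Omega_2=\Omega\cap\{t>s\}$, with $U_2\le U_1$ on $\Omega\cap\{t=s\}$. Let $U$ equal $\max(U_1,U_2)$ in $\Omega_2$ and $U_1$ elsewhere. Then $U$ is a height function and, for every convex $\eta$,
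\[
\mu_\eta^+[U](\Omega)\le\mu_\eta^+[U_1](\Omega)+\mu_\eta^+[U_2](\Omega_2).
\]
\end{lemma}

\begin{lemma}\label{block}
Let $z_0=(t_0,x_0)$, $u\in\R$, $\tau\in(0,\infty]$, $a\ge E(1,\xi)$ and $\Lambda(\xi,a)<\infty$. For $t\ge t_0$ define the \emph{block}
\[
P(t,x)=u+\min_{0\le v\le K}\big\{v(x-x_0)-(t-t_0)f(v)+\min(t-t_0,\tau)\,d(v)\big\}.
\]
Let $\Sigma$ be the segment $x=x_0+\xi(t-t_0)$, $t_0\le t\le t_0+\tau$. Then $P$ is a height function, $P=u+a(t-t_0)$ on $\Sigma$, and $m_v[P]$ is the measure $d(v)\,dt$ on $\Sigma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{key}]
\emph{Step 1: a pointwise inequality.} Note that $r(\alpha)\le p\le r(\beta)$ and $\bar f\le f(p)$. For $c\le f(p)$ put $\Phi_\theta(\rho)=(f(\rho)-c)h_\theta(\rho)-(\rho-p)g_\theta(\rho)$. By \eqref{rel},
\[
\Phi_\theta(\rho)=\int_\theta^{h'(\rho)}\big[(\rho-p)(j(\sigma)-c)-(r(\sigma)-p)(f(\rho)-c)\big]d\sigma .
\]
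The function $v\mapsto(f(v)-c)/(v-p)$ is nonincreasing on each side of $p$. So if $\rho$ and $r(\theta)$ lie on the same side of $p$, the integrand has the sign of $\rho-r(\sigma)$, and $\Phi_\theta(\rho)\ge0$. Moreover $\Phi_\beta=\Phi_\alpha+(\beta-\alpha)(\bar f-c)(p-\rho)$. Using $\Phi_\beta\ge0$ for $\rho\ge p$ and $\Phi_\alpha\ge0$ for $\rho\le p$, we get
\begin{equation}\label{pw}
\Phi_\beta(\rho)\ge(\beta-\alpha)(\bar f-c)(\rho-p)^-\qquad(0\le\rho\le K).
\end{equation}

\emph{Step 2: a test function.} Write $z=(t_0,x_0)$, and let $x_R(t)=x_0+\lambda(t_0-t)$ be the right side of $\Delta$. By Fubini's theorem and continuity we may lower the apex slightly, and assume that $U$ is differentiable and solves its equation at a.e.\ point of this side. Let $m$ be the maximum of $W$ on the base. Fix $\varepsilon>0$ and set
\[
M(t)=\max\Big(m+2\varepsilon,\ \max_{\overline\Delta\cap\{t'\le t\}}W\Big),\qquad w=W-M(t)\le0 .
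\]
The function $M$ is Lipschitz and nondecreasing. We have $\partial_xw=\rho-p$ and $\partial_tw=c-f(\rho)$, where $c=\bar f-\dot M(t)\le f(p)$.

Let $0<\delta<\varepsilon$, and let $\psi$ be smooth and nondecreasing, with $\psi=0$ on $(-\infty,-\delta]$ and $\psi(0)=1$. Let
\[
\chi_n=\min\{1,(n[\lambda(t_0-t)-|x-x_0|]-1)^+\}.
\]
Then $\chi_n\psi(w)$ is Lipschitz, $[0,1]$-valued and compactly supported in $\Delta$. Hence
\[
\mu^+(\Delta)\ge\langle\mu,\chi_n\psi(w)\rangle=\iint\chi_n\psi'(w)\Phi_\beta(\rho)-\iint\psi(w)\big[h_\beta(\rho)\partial_t\chi_n+g_\beta(\rho)\partial_x\chi_n\big].
\]
The last bracket is nonpositive, because $\partial_t\chi_n=-\lambda|\partial_x\chi_n|$ and $|g_\beta|\le\lambda h_\beta$. Apply \eqref{pw} and let $n\to\infty$:
\begin{equation}\label{test}
\begin{aligned}
\mu^+(\Delta)&\ge(\beta-\alpha)\iint_\Delta\dot M\,\psi'(w)(\partial_xw)^-\\
&\ge(\beta-\alpha)\int\dot M(t)\Big[\psi\big(\max_xw(t,x)\big)-\psi\big(w(t,x_R(t))\big)\Big]dt .
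\end{aligned}
\end{equation}

\emph{Step 3.} If $\dot M(t)>0$ then $\max_xw(t,x)=0$, since otherwise $M$ is constant near $t$. We claim that also $w(t,x_R(t))<0$ for a.e.\ such $t$. Indeed, at a.e.\ time when $w(t,x_R(t))=0$, we have $\rho\ge p$ at that point, and the derivative of $w$ along the side vanishes. This gives
\[
\dot M=\bar f-f(\rho)-\lambda(\rho-p)\le f(p)-f(\rho)-\lambda(\rho-p)\le0 .
\]
Letting $\delta\to0$ in \eqref{test}, we obtain $\mu^+(\Delta)\ge(\beta-\alpha)\int\dot M\ge(\beta-\alpha)(W(z)-m-2\varepsilon)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{curve}]
\emph{Step 1: one time step.} Let $\Delta'=\Delta((t,x),\sigma)\subset\Delta$, and consider the compact set
\[
\mathcal A=\Big\{\Big(\xi,\frac{U(t,x)-U(t-\sigma,x-\sigma\xi)}{\sigma}\Big):|\xi|\le\lambda\Big\}.
\]
We claim that the convex hull of $\mathcal A$ contains a point $\bar b$ with $\sigma\Lambda(\bar b)\le\mu^+(\Delta')$. We have $\Lambda(\xi,a)=\sup_\chi\int\chi\,(j-\xi r+a)\,d\theta$, where $\chi:\R\to[0,1]$ is measurable with compact support. By the minimax theorem it is enough to show, for each $\chi$, that
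\begin{equation}\label{mm}
\sigma\min_{(\xi,a)\in\mathcal A}\int\chi\,(j-\xi r+a)\,d\theta\le\mu^+(\Delta').
\end{equation}
For $\chi=1_{[\alpha,\beta]}$ this is Lemma \ref{key}. Now let $\chi$ be general, with $\int\chi>0$. Since $r$ is continuous and monotone, there is an interval with $\beta-\alpha=\int\chi$ and $\int_\alpha^\beta r=\int\chi r$. Let $\ell$ be the chord of $f$ between $r(\alpha)$ and $r(\beta)$, or the tangent if these coincide. Then $(1_{[\alpha,\beta]}-\chi)(j-\ell\circ r)\ge0$, so $\int\chi j\le\int_\alpha^\beta j$. This proves \eqref{mm}.

\emph{Step 2: iteration.} Let $\sigma=\tau/n$. We define points $z_k=(t_k,x_k)$ backward from $z_0=z$, with $t_{k+1}=t_k-\sigma$. Let $\mathcal A_k$ and $\bar b_k$ be given by Step 1 for $\Delta_k=\Delta(z_k,\sigma)$, and let $e_k=\sum_{i<k}(b_i-\bar b_i)$. Since $\bar b_k$ is in the convex hull of $\mathcal A_k$, we can choose $b_k\in\mathcal A_k$ with $e_k\cdot(b_k-\bar b_k)\le0$. Let $z_{k+1}$ be the corresponding point of the base of $\Delta_k$. The sets $\mathcal A_k$ are uniformly bounded, so $|e_{k+1}|^2\le|e_k|^2+C$, and therefore $\sigma|e_k|=O(\sqrt\sigma)$. For $k<l$ it follows that
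\[
\big(x_k-x_l,\ U(z_k)-U(z_l)\big)=\sigma\sum_{k\le i<l}\bar b_i+O(\sqrt\sigma).
\]
By convexity, and because the $\Delta_i$ are disjoint,
\[
(t_k-t_l)\,\Lambda\Big(\frac1{l-k}\sum_{k\le i<l}\bar b_i\Big)\le\mu^+\Big(\bigcup_{k\le i<l}\Delta_i\Big).
\]
Along a subsequence the polygonal lines through the $z_k$ converge uniformly to a curve $\gamma$. Given a subarc $A$, let $[t_l,t_k]$ converge to its time interval from inside. Since $\mu^+$ is a finite measure on $\Delta$, the upper limit of the right side is at most $\mu^+(A\cap\Delta)$. Lower semicontinuity of $\Lambda$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{max}]
The gradient of $U$ equals a.e.\ that of $U_1$ or of $U_2$, so $U$ is a height function. Write $\rho_i=\partial_xU_i$, $\eta_i=\eta(\rho_i)$, $q_i=q(\rho_i)$ and $w=U_2-U_1$. Then
\begin{equation}\label{tartar}
\begin{aligned}
(\eta_2-\eta_1)\partial_tw+(q_2-q_1)\partial_xw&=(\rho_2-\rho_1)(q_2-q_1)-(f(\rho_2)-f(\rho_1))(\eta_2-\eta_1)\\
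&=\frac12\int_{\rho_1}^{\rho_2}\!\!\int_{\rho_1}^{\rho_2}(\eta'(v)-\eta'(v'))(f'(v)-f'(v'))\,dv\,dv'\le0 .
\end{aligned}
\end{equation}
Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. Extend $\psi(w)$ by $0$ outside $\Omega_2$. Let $0\le\phi\le1$ be a test function. By \eqref{tartar},
\begin{multline*}
-\iint\Big([\eta_1+\psi(w)(\eta_2-\eta_1)]\partial_t\phi+[q_1+\psi(w)(q_2-q_1)]\partial_x\phi\Big)\\
\le\langle\mu_\eta[U_1],\phi(1-\psi(w))\rangle+\langle\mu_\eta[U_2],\phi\psi(w)\rangle .
\end{multline*}
The right side is at most the claimed bound. The left side tends to $\langle\mu_\eta[U],\phi\rangle$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{block}]
On $\Sigma$ we have $P=u+(t-t_0)\min_v\max(\xi v-f(v),a)=u+a(t-t_0)$. The expression minimized in the definition of $P$ is convex in $v$, because $d-f$ and $-f$ are convex. Its derivative is $x-X_v(t)$, where
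\[
X_v(t)=x_0+(t-t_0)f'(v)-\min(t-t_0,\tau)\,d'(v).
\]
At a point where $P$ is differentiable, $\rho=\partial_xP$ is the minimizer and $\partial_tP=-f(\rho)+1_{t<t_0+\tau}\,d(\rho)$. If $d(v)>0$ and $t<t_0+\tau$, then $0<v<K$ and $(t,X_v(t))\in\Sigma$. Such a $v$ is thus not a minimizer off $\Sigma$, and $P$ is a height function.

Finally, $\rho>w$ is equivalent to $x<X_w(t)$ for a.e.\ $(x,w)$. So the entropy $(\rho-v)^+$ and its flux are $\int_v^K1_{x<X_w}dw$ and $\int_v^Kf'(w)1_{x<X_w}dw$. Hence
\[
m_v=\int_v^K(\dot X_w-f'(w))\,\delta_{x=X_w(t)}\,dw=-1_{t<t_0+\tau}\int_v^Kd'(w)\,\delta_{x=X_w(t)}\,dw ,
\]
which is $d(v)\,dt$ on $\Sigma$, since $d(K)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}
\begin{proposition}\label{approx}
Let $U$ be a height function in a convex open set $\Omega$, with $\mu^+(\Omega)<\infty$. Let $z^1,\dots,z^N$ be the apexes of triangles contained in $\Omega$ whose bases lie on the line $t=s$. There is a finite union $\Gamma$ of Lipschitz curves and, for each $\varepsilon>0$, a height function $U^\varepsilon$ on $\{t>s\}$, such that
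\[
U^\varepsilon(z^i)\ge U(z^i),\qquad U^\varepsilon\le U+C\varepsilon\ \text{ on }\overline\Omega\cap\{t\ge s\},\qquad I^0_{\{t>s\}}[\partial_xU^\varepsilon]\le\mu^+(\Gamma\cap\Omega).
\]
Here $C$ depends only on $f$.
\end{proposition}

\begin{proof}
For $i=1,\dots,N$ in turn, follow the curve of Lemma \ref{curve} backward from $z^i$, and stop it when it reaches $t=s$ or meets one of the curves already drawn. Let $\Gamma$ be the union of these curves. Cut $\Gamma$ into finitely many arcs of duration at most $\varepsilon$, with the $z^i$ and the meeting points among the endpoints. The open arcs are disjoint, so their endpoints $z_k,z_k'$ satisfy
\begin{equation}\label{sumc}
\sum_kc(z_k,z_k')\le\mu^+(\Gamma\cap\Omega).
\end{equation}
Each lower end $z_k$ either lies on $t=s$ or is the upper end of another arc.

Let $P_k$ be the block with segment $[z_k,z_k']$ that takes the values of $U$ at $z_k$ and $z_k'$. It exists by \eqref{hl} and \eqref{sumc}. Let $U^\varepsilon(t,\cdot)$ be the maximum of the blocks that have started by time $t$. A block that starts after time $s$ initially equals $U(z_k)+E(\cdot-z_k)$. By \eqref{hl} it then lies below the block whose segment ends at $z_k$. We can therefore add the blocks in order of starting time, and apply Lemmas \ref{max} and \ref{block} for each $v$. This gives $I^0[\partial_xU^\varepsilon]\le\sum_kc(z_k,z_k')$.

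Each $z^i$ is the upper end of an arc, so $U^\varepsilon(z^i)\ge U(z^i)$. Finally, the function $d$ of a block is bounded in terms of $f$ alone. Hence $P_k\le U(z_k)+E(\cdot-z_k)+C\varepsilon\le U+C\varepsilon$.
\end{proof}

To prove the theorem we may assume $\mu^+(\Omega)<\infty$. Let $\Delta$ be a triangle with closure in $\Omega$. Apply Proposition \ref{approx} in $\Delta$, with a $1/n$-dense set of points and $\varepsilon=1/n$. We obtain sets $\Gamma_n$ and height functions $U_n$. These are uniformly Lipschitz, so they converge to $U$ uniformly on $\Delta$. Thus $\rho_n=\partial_xU_n$ and $f(\rho_n)=-\partial_tU_n$ converge weakly to $\rho$ and $f(\rho)$. Strict concavity of $f$ then gives $\rho_n\to\rho$ in $L^1(\Delta)$. Each $m_v^+(\Delta)$ is lower semicontinuous for this convergence. By Fatou's lemma,
\[
\mu^+(\Delta)\le I^0_\Delta[\rho]\le\liminf_nI^0_\Delta[\rho_n]\le\mu^+\Big(\Delta\cap\bigcup_n\Gamma_n\Big).
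\]
All these quantities are therefore equal. The measure $\int m_v^+dh'(v)$ dominates $\mu^+$ and has the same finite mass on $\Delta$, so the two agree on $\Delta$. Countably many triangles cover $\Omega$. The last assertion follows from $\mu_\eta=\int\eta''(v)m_v\,dv$. \qed

\subsection{The reversed problem}
Let $\rho(\cdot,\cdot)$ be a weak solution on $(-\infty,0)\times(0,1)$ with finite bulk action on bounded time intervals. Then $\tilde\rho(t,x)=\rho(-t,1-x)$ is also a weak solution. Let $U$ be its height function, and $u_0(t),u_1(t)$ its traces at $x=0,1$. Its action with the reservoirs exchanged is
\[
\tilde J_T[U]=\mu^+[U]((0,T)\times(0,1))+\int_0^T[i^l(u_0,\rho_r)+i^r(u_1,\rho_l)]\,dt .
\]
The density of a maximum of two height functions equals a.e.\ one of the two densities, and the same then holds for its traces. So Lemma \ref{max} gives
\begin{equation}\label{sub}
\tilde J_T[\max(U_1,U_2)]\le\tilde J_T[U_1]+\tilde J_T[U_2].
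\end{equation}
Below, maxima in $x$ are taken over $[0,1]$. If $\rho_l<\rho_r$, let $\bar f$ be the mean of $j$ on either interval in \eqref{area}, and set
\[
M(t)=\max_x[U(t,x)-\rho_cx],\qquad G_T[U]=\Theta[M(T)-M(0)+\bar fT].
\]
If $\rho_l\ge\rho_r$, set
\[
D_w(t)=\max_x[U(t,x)-wx+tf(w)],\qquad G_T[U]=\int_{\rho_r}^{\rho_l}[D_{\varphi(v)}(0)-D_{\varphi(v)}(T)]\,dh'(v).
\]

\begin{lemma}\label{rev}
$J_{(-T,0)}[\rho]=S[\rho(0,\cdot)]-S[\rho(-T,\cdot)]+\tilde J_T[U]-G_T[U]$.
\end{lemma}

\begin{lemma}\label{mp}
Let $U,B$ be height functions on $[0,T]\times[0,1]$ whose densities have strong traces $u_i,b_i$ at $x=i\in\{0,1\}$. Let $D(t)=\max_x(U-B)(t,x)$. The following hold for a.e.\ $t$.

(i) If $i\in\{0,1\}$ is a maximizer, then $\dot D=f(b_i)-f(u_i)$. Moreover $u_0\le b_0$ if $i=0$, and $u_1\ge b_1$ if $i=1$.

(ii) Suppose some maximizer lies in $(0,1)$. Then $\dot D\ge0$ if $B$ is affine, and $\dot D\le0$ if $\mu^+[U]=0$.
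\end{lemma}

\begin{proof}[Proof of Lemma \ref{rev}]
Reversal changes the sign of $\mu$ and exchanges the boundaries. By \eqref{diff},
\[
J_{(-T,0)}-\tilde J_T=-\mu[U]((0,T)\times(0,1))+\int_0^T[g_{\theta_l}(u_1)-g_{\theta_r}(u_0)]\,dt .
\]
Let $H(t)=\int_0^1h_{\theta_l}(\tilde\rho(t,x))\,dx+(\theta_r-\theta_l)U(t,0)$. Apply Green's formula to the pair $(h_{\theta_l},g_{\theta_l})$. Since $g_{\theta_l}(u)-g_{\theta_r}(u)=\int_{\theta_l}^{\theta_r}(f(u)-j)\,d\theta$ and $\frac d{dt}U(t,0)=-f(u_0)$, the right side equals $H(0)-H(T)-T\int_{\theta_l}^{\theta_r}j$.

On the other hand, $S_0[\rho(-t,\cdot)]$ equals $H(t)-\Theta M(t)$ in case \eqref{S1}. In case \eqref{S2} it equals $H(t)+\int_{\rho_r}^{\rho_l}[D_{\varphi(v)}(t)-tf(v)]\,dh'(v)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mp}]
(i) Two Lipschitz functions have the same derivative a.e.\ on the set where they agree. Apply this to $D$ and $(U-B)(\cdot,i)$. The inequalities follow by passing to the limit in difference quotients of $U-B$ at $x=i$.

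(ii) Let $y$ be an interior maximizer and let $\tau$ be small. If $B$ is affine with slope $w$, then \eqref{hl} is an equality for $B$ between $(t,y)$ and $(t+\tau,y+\tau f'(w))$. Hence $D(t+\tau)\ge D(t)$. If $\mu^+[U]=0$, Lemma \ref{curve} gives a point at time $t-\tau$ from which \eqref{hl} is an equality for $U$ at $(t,y)$. Hence $D(t)\le D(t-\tau)$.
\end{proof}

Recall that $S$ is continuous and vanishes on $\mathcal S$. By Lemma \ref{rev}, Theorem \ref{th2} reduces to two statements.

\smallskip
(A) $\tilde J_T[U]\ge G_T[U]$ for all $U$ and $T$.

(B) From any $U(0,\cdot)$ starts a height function with $\tilde J_T\le G_T$ for all $T$, such that $\rho(-t,\cdot)$ converges to an element of $\mathcal S$. Outside the MC phase it reaches this element in finite time.

\smallskip\noindent
Both statements are invariant under the transformation $\rho(t,x)\mapsto K-\rho(t,1-x)$. It replaces $f,h,\rho_l,\rho_r$ by $f(K-\cdot)$, $h(K-\cdot)$, $K-\rho_r$, $K-\rho_l$, and preserves our hypotheses.

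\section{The case $\rho_l<\rho_r$}\label{s4}
\subsection{The inequality $S\le V$}
The function $t\mapsto\tilde J_t$ is nondecreasing and $M$ is Lipschitz. So (A) follows if we prove
\begin{equation}\label{rate}
\Theta(\dot M+\bar f)\le\frac d{dt}\tilde J_t\qquad\text{for a.e. }t.
\end{equation}
If $M(t)$ is attained at $y\in(0,1)$, apply Lemma \ref{key} in $\Delta((t,y),\tau)$, with the interval $[\alpha,\beta]$ of \eqref{area}. It gives $\Theta[M(t)-M(t-\tau)+\bar f\tau]\le\tilde J_t-\tilde J_{t-\tau}$ for small $\tau$, hence \eqref{rate}.

If $M(t)$ is attained at $0$, Lemma \ref{mp} gives $u_0\le\rho_c$ and $\dot M=-f(u_0)$. We may assume $f(u_0)<\bar f$. Since $\bar f\le f(\rho_c)$, concavity gives $f\le f(u_0)$ on $[0,u_0]$. By \eqref{area},
\[
\Theta(\dot M+\bar f)=\int_{\rho_l}^{\rho_r}[f(v)-f(u_0)]\,dh'(v)\le\int_{u_0<v<\rho_r}[f(v)-f(u_0)]^+dh'(v)\le i^l(u_0,\rho_r).
\]
A maximizer at $1$ is treated in the same way, with $i^r(u_1,\rho_l)$.

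\subsection{The inequality $S\ge V$ and a minimizing path}
We may assume $f(\rho_l)\le f(\rho_r)$. Then $\rho_l<\rho^*$ and $\bar f>f(\rho_l)$. Let $r_-=r(\alpha)$ and $r_+=r(\beta)$. These are distinct, because $r$ is constant only where $j=0$. Let $v\mapsto\xi v-a$ be the chord of $f$ between them. We have $f(r_+)-f(r_-)=\Psi'(\alpha)\le0$. So $\xi\le0$, with equality only on the coexistence line. It follows that $r_+>\rho^*$ and $f(r_+)\le\bar f$. If $\rho_r<\rho^*$ then $\bar f\le f(\rho_r)$. Therefore
\begin{equation}\label{rp}
r_+\ge\max(\rho^*,\varphi(\rho_r)).
\end{equation}
Also $\Lambda(\xi,a)=\Theta(\bar f-\xi\rho_c+a)$.

\medskip\noindent\textbf{First stage.}
Choose a point $y$ at which $M(0)$ is attained. Let $t^*=y/|\xi|$ if $\xi<0$, and $t^*=\infty$ if $\xi=0$. If $t^*=0$ this stage is empty. Otherwise let $P$ be the block that starts from $(0,y)$ at height $U(0,y)$, with parameters $\xi,a$ and duration $t^*$. Let $U_1$ be the entropy solution issued from $U(0,\cdot)$ with left datum $\rho_r$ and right datum $\rho_l$, so that $\tilde J[U_1]=0$. On $[0,t^*]$ define $U=\max(U_1,P)$. By \eqref{hl} this has the right initial value.

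Let $R(s)$ be the minimizer of $v\mapsto sv-f(v)$. It is nonincreasing, and $R(0)=\rho^*$. The density of $P$ is $\max(r_+,R(\frac{x-y}t))$ to the left of $\Sigma$ and $\min(r_-,R(\frac{x-y}t))$ to the right. By \eqref{adm} and \eqref{rp}, $P$ has no boundary cost, unless $\xi=0$ and $y\in\{0,1\}$. In that case $\Sigma$ lies on the boundary, and the bulk cost is replaced by the boundary cost $i^l(\rho_l,\rho_r)=i^r(\rho_r,\rho_l)=\Lambda(\xi,a)$ per unit time. In all cases \eqref{sub} gives $\tilde J_t[U]\le t\Lambda(\xi,a)$.

Evaluating $P$ on $\Sigma$ gives $M(t)\ge M(0)+(a-\xi\rho_c)t$, that is, $G_t\ge t\Lambda(\xi,a)$. Thus $\tilde J_t\le G_t$. By (A) these are equalities, so $M(t)$ is attained on $\Sigma$. In particular $M(t^*)=U(t^*,0)$ if $t^*<\infty$.

\medskip\noindent\textbf{Second stage.}
Suppose $t^*<\infty$. Let $U_2$ be the entropy solution issued from $U(t^*,\cdot)$ with the same boundary data as $U_1$, and let
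\[
Q(t,x)=U(t^*,0)+\min_{0\le v\le\rho_l}[vx-(t-t^*)f(v)].
\]
For $t\ge t^*$ define $U=\max(U_2,Q)$. The density of $Q$ is the rarefaction wave $\min(\rho_l,R(\frac x{t-t^*}))$. Its only cost is $i^l(\rho_l,\rho_r)=\Theta(\bar f-f(\rho_l))$ per unit time. Moreover $M(t)\ge Q(t,0)=M(t^*)-(t-t^*)f(\rho_l)$. By \eqref{sub}, $\tilde J_t\le G_t$ for all $t$.

\medskip\noindent\textbf{Relaxation.}
Statement (A) applied to $U_1$ and $U_2$ shows that they are bounded above by $C-\bar ft$. On the other hand, $Q$ (if $\xi<0$) and $P$ (if $\xi=0$) are bounded below by $-C-f(\rho_l)t$. Since $\bar f>f(\rho_l)$, after a finite time $U=Q$ or $U=P$. After a further finite time the density is $\rho_l$ in the first case, and $\rho_r1_{(0,y)}+\rho_l1_{(y,1)}$ in the second. This proves (B).

\section{The case $\rho_l\ge\rho_r$}\label{s5}
\subsection{The inequality $S\le V$}
Let $v\in[\rho_r,\rho_l]$ and $w=\varphi(v)$. Apply Lemma \ref{mp} with $B=wx-tf(w)$. At an interior maximizer, $\dot D_w\ge0$. If $0$ is a maximizer, then $u_0\le w$ and $-\dot D_w=f(u_0)-f(v)$. This can be positive only if $v<u_0<w$. The boundary $x=1$ is similar. Hence, for a.e.\ $t$,
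\[
-\dot D_w\le1_{v<u_0}[f(u_0)-f(v)]^++1_{v>u_1}[f(u_1)-f(v)]^+ .
\]
The integral of the right side against $dh'(v)$ over $[\rho_r,\rho_l]$ is at most $i^l(u_0,\rho_r)+i^r(u_1,\rho_l)$. This proves (A).

\subsection{The inequality $S\ge V$ and a minimizing path}
\noindent\textbf{Construction.}
Let $\mathcal W=[\varphi(\rho_l),\varphi(\rho_r)]$ and
\[
B(t,x)=\min_{w\in\mathcal W}[D_w(0)+wx-tf(w)].
\]
Since $w\mapsto D_w(0)$ is convex, the minimizer is unique for $t>0$. So $B$ is a height function, $C^1$ for $t>0$ and concave in $x$, and its density is this minimizer. Let $b_0(t),b_1(t)$ be its boundary values, and let $F_i=\varphi(b_i)\in[\rho_r,\rho_l]$. As functions of $w$, $D_w(0)$ is nonincreasing and $D_w(0)+w$ is nondecreasing. Hence $b_0\ge\min(\rho^*,\varphi(\rho_r))$ and $b_1\le\max(\rho^*,\varphi(\rho_l))$. In other words,
\begin{equation}\label{F}
F_0\le\rho^*\ \text{ or }\ F_0=\rho_r,\qquad F_1\ge\rho^*\ \text{ or }\ F_1=\rho_l .
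\end{equation}
As in \cite{bah}, let $U$ be the entropy solution issued from $U(0,\cdot)$ with boundary data $F_0(t)$ at $0$ and $F_1(t)$ at $1$.

We first show that $U\le B$. This holds at $t=0$. Apply Lemma \ref{mp} to $D=\max_x(U-B)$. At an interior maximizer, $\dot D\le0$. If $0$ is a maximizer, then $u_0\le\varphi(F_0)$, and \eqref{adm} forces $u_0\in\{F_0,\varphi(F_0)\}$. Thus $f(u_0)=f(b_0)$ and $\dot D=0$. The same holds at $x=1$, so $D\le0$.

Let $\bar D_w$ be defined as $D_w$, with $B$ in place of $U$. For $w\in\mathcal W$ we then have $D_w\le\bar D_w$. Equality holds at $t=0$, by the definition of $B$. As $B$ is $C^1$ and concave in $x$,
\[
-\frac d{dt}\bar D_{\varphi(v)}=1_{v<F_0}[f(F_0)-f(v)]+1_{v>F_1}[f(F_1)-f(v)].
\]
On the other hand,
\[
i^l(u_0,\rho_r)\le\int_{\rho_r}^{F_0}[f(F_0)-f(v)]\,dh'(v).
\]
Indeed, both sides vanish if $F_0=\rho_r$. Otherwise $\rho_r<F_0\le\rho^*$ by \eqref{F}. Then by \eqref{adm} we have $u_0\ge F_0$, $f(u_0)\le f(F_0)$, and $f\ge f(u_0)$ on $[F_0,u_0]$, which gives the bound. The symmetric bound holds for $i^r(u_1,\rho_l)$. Integrating in time,
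\[
\tilde J_T[U]\le\int_{\rho_r}^{\rho_l}[\bar D_{\varphi(v)}(0)-\bar D_{\varphi(v)}(T)]\,dh'(v)\le G_T[U].
\]

\medskip\noindent\textbf{Relaxation in the MC phase.}
Here $\rho^*\in\mathcal W$. Let $D_{\rho^*}(0)$ be attained at $y$. By \eqref{hl} and $U\le B$,
\[
U(0,y)+E(t,x-y)\le U(t,x)\le D_{\rho^*}(0)+\rho^*x-tf(\rho^*).
\]
The difference of the two bounds tends to $0$ uniformly as $t\to\infty$. Hence the integral of $f(\rho^*)-f(\tilde\rho)$ over $(T,T+1)\times(0,1)$ tends to $0$, and so does that of $|\tilde\rho-\rho^*|$. By the entropy inequality, $\int|\tilde\rho(t,x)-\rho^*|\,dx-Ct$ is nonincreasing. Thus $\tilde\rho(t,\cdot)\to\rho^*$ in $L^1$.

\medskip\noindent\textbf{Relaxation outside the MC phase.}
We may assume $\rho_r\le\rho_l<\rho^*$. Then $f'\le f'(\varphi(\rho_l))<0$ on $\mathcal W$, while $w\mapsto D_w(0)+wx$ is $1$-Lipschitz. So after a finite time $F_0=F_1=\rho_l$. From then on $f(u_0)\le f(\rho_l)$ and $u_1\le\rho^*$, by \eqref{adm}.

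Consider $\max_x[U-\rho^*x]-U(t,0)\ge0$. By Lemma \ref{mp}, this quantity decreases at rate at least $f(\rho^*)-f(\rho_l)$ while it is positive. It therefore vanishes from some time $T_1$ on. For $t>T_1$ we get $u_0\le\rho^*$, hence $u_0=\rho_l$. Let
\[
A_w(t,x)=U(T_1,0)+wx-(t-T_1)f(w),\qquad A=\max(A_{\rho_l},A_{\rho^*}).
\]
Then $U\le A$ at $t=T_1$, and $U=A=A_{\rho_l}$ on $x=0$. If $U-A$ is maximal at $x=1$, the density of $A$ there is at most $u_1\le\rho^*$, so its flux is at most $f(u_1)$. Lemma \ref{mp} thus gives $U\le A$ for $t\ge T_1$. For large $t$, $A=A_{\rho_l}$ on $[0,1]$. Also $U\ge A_{\rho_l}$ for large $t$, by \eqref{hl} applied between $(t-x/f'(\rho_l),0)$ and $(t,x)$. So $\tilde\rho\equiv\rho_l$ after a finite time. This proves (B) and completes the proof of Theorem \ref{th2}. \qed

\appendix
\section{The rate function of TASEP}
We use the normalization of \cite{qt}: densities lie in $[-1,1]$, $f(u)=(1-u^2)/2$, and $h(u)=\frac{1+u}2\log(1+u)+\frac{1-u}2\log(1-u)$. Translating the density interval does not affect Section \ref{s3}. We need the following results of \cite[Section 2]{qt}.

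\smallskip
(a) The large deviation principle holds with a rate function $\mathcal I_\star$. It is infinite unless $U(0,\cdot)=U_{\rm ic}$. Otherwise it is the lower limit of $J^0$ along certain height functions, called elementary, that converge to $U$.

(b) $\mathcal I_\star(U)\le\sup\sum_iI_{\rm rw}(t_{i-1},t_i)$, where the supremum is over partitions of $[0,T]$. Here $I_{\rm rw}(s,t)$ is the fixed-time rate function from $U(s,\cdot)$ to $U(t,\cdot)$. It is a limit of infima, over increasingly fine finite sets $\{x_i\}$, of the quantity
\begin{equation}\label{rw}
\min\sum_k\int_\R\big[h(\phi_k'(x))-h(\partial_xp_k(t,x))\big]dx,\qquad p_k(t',x)=U(s,y_k)+E(t'-s,x-y_k).
\end{equation}
The minimum is over finite sets of points $y_k$ and $1$-Lipschitz functions $\phi_k$ such that $p_k(t,\cdot)\le\phi_k\le p_k(s,\cdot)$ and $\max_k\phi_k(x_i)=U(t,x_i)$ for all $i$.

\begin{proof}[Proof of Corollary \ref{cor}]
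Suppose height functions $U_n$ converge to $U$ with bounded $J^0$. Their productions $\mu[U_n]$ are locally bounded measures. By Murat's lemma and the div-curl lemma (\cite{tar}), the expression \eqref{tartar} with $\eta=h$ has mean zero when $\rho_1,\rho_2$ are independent samples of the limiting Young measure. This expression is strictly negative for $\rho_1\ne\rho_2$. So the densities converge strongly, $U$ is a height function, and $J^0[\partial_xU]\le\liminf J^0[\partial_xU_n]$. By (a), $\mathcal I_\star$ is at least the claimed rate function.

For the converse, by (b) it is enough to bound \eqref{rw} by $\mu^+((s,t)\times\R)$, which we may assume finite. Carry out the construction of Proposition \ref{approx} in $(s,t)\times\R$ with the points $(t,x_i)$. The set $\Gamma$ is a union of trees, rooted at points $(s,y_k)$. Let $U_k^\varepsilon$ be the maximum of the blocks of the $k$-th tree. As in that proof, it is a height function, and
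\[
\sum_k\mu^+[U^\varepsilon_k]((s,t)\times\R)\le\mu^+((s,t)\times\R).
\]
By \eqref{hl} and $f\ge0$ we have $p_k\le U_k^\varepsilon\le p_k(s,\cdot)$. In particular $U_k^\varepsilon=p_k$ at time $s$, and also for $|x-y_k|\ge t-s$. Since $p_k$ produces no entropy, Green's formula gives
\[
\int_\R\big[h(\partial_xU_k^\varepsilon(t,x))-h(\partial_xp_k(t,x))\big]dx=\mu[U_k^\varepsilon]((s,t)\times\R)\le\mu^+[U_k^\varepsilon]((s,t)\times\R).
\]
Let $\phi_k$ be the uniform limit of $U_k^\varepsilon(t,\cdot)$ along a subsequence $\varepsilon\to0$. The two bounds on $U^\varepsilon$ in Proposition \ref{approx} give $\max_k\phi_k(x_i)=U(t,x_i)$. By convexity of $h$, the integrals are lower semicontinuous in this limit, and the bound on \eqref{rw} follows.
\end{proof}

\end{document}
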